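Claude

*Autonomous unpublished manuscript*

Géométrie algébrique / *Algebraic Geometry*

# From subvarieties of codimension 2 to curves on an abelian variety

***Abstract*** – *A complex principally polarized abelian variety $(X,\theta)$ contains a subvariety whose class is an odd multiple of $\theta^2/2$ if and only if it is, up to an isogeny of odd degree, a direct factor of a product of Jacobians. More generally, the integral Hodge conjecture for curves on $X$ holds at a prime $p$ if and only if the single class $\theta^p/p$ is algebraic. For very general $X$, we deduce congruences on the Chern classes of algebraic rank $2$ bundles which the Riemann–Roch theorem does not detect.*

**Des sous-variétés de codimension 2 aux courbes sur une variété abélienne**

***Résumé*** – *Une variété abélienne principalement polarisée complexe $(X,\theta)$ contient une sous-variété de classe un multiple impair de $\theta^2/2$ si et seulement si elle est, à isogénie de degré impair près, facteur direct d'un produit de jacobiennes. Plus généralement, la conjecture de Hodge entière pour les courbes de $X$ est vraie en un nombre premier $p$ si et seulement si $\theta^p/p$ est algébrique. Pour $X$ très générale, on en déduit des congruences sur les classes de Chern des fibrés algébriques de rang $2$.*

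&nbsp;

Let $(X,\theta)$ be a complex principally polarized abelian variety of dimension $n\ge 3$, and put $\theta_k=\theta^k/k!$. Which $X$ contain a subvariety of class $d\theta_2$ with $d$ odd? Debarre raised the question for general $X$ in [6]. He also gave a sufficient condition: that $X$ contain a curve of class $c\theta_{n-1}$ with $c$ odd.

Curves have since become much better understood. Beckmann and de Gaay Fortman [3] proved that if $\theta_{n-1}$ is algebraic, so are all the $\theta_k$ and all integral Hodge classes of degree $2n-2$. By [3] and Voisin [16], this happens exactly when $X$ is a direct factor of a product of Jacobians. For very general $X$, Engel, de Gaay Fortman and Schreieder [7] showed that no odd multiple of $\theta_k$ is algebraic when $n\ge4$ and $1<k<n$. Engel and Schreieder [8] extended this to multiples prime to $p$, for each prime $p\le (k+1)/2$. In these two papers, the statements in other codimensions are reduced to statements on curves by degenerating $X$. On a *given* $X$, the known implications go from curves to cycles of higher dimension.

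We prove the converse, for every $X$: *there is a subvariety of class $d\theta_2$ with $d$ odd if and only if there is a curve of class $c\theta_{n-1}$ with $c$ odd*. Debarre's sufficient condition is therefore necessary. The same holds at every prime $p$, with codimension $p$ in place of codimension $2$ (Theorem 6). Consequently, *the integral Hodge conjecture holds for curves on $X$ if and only if $\theta^p/p$ is algebraic for all primes $p<n$*. There is a version for abelian varieties without a principal polarization. We also find that *a smooth cubic threefold has universally trivial $CH_0$ group if and only if $\theta^2/2$ is algebraic on its intermediate Jacobian*. The new ingredient is that, modulo $p$, the divided powers of a cycle class of codimension exactly $p$ are Chern classes (Theorem 5).

For $d$ even, [6] looks for an analogue of Hartshorne's conjecture. We do not settle this question for very general $X$, and our result in that case is only numerical: *if $n\ge6$ and $V$ is a smooth subvariety of class $e\theta^2$ and canonical class $a\theta|_V$, the polynomial $T^2-aT+e$ splits modulo every prime $p\le n/2$*. Some assumption on $X$ is needed in the conjecture: *in every dimension $n\geq 4$, a dense set of $(X,\theta)$ contain a smooth subvariety of class $e\theta^2$, with ample normal bundle, which is not an almost complete intersection*.

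## 1. Preliminaries

Let $X$ be a complex abelian variety of dimension $n\ge2$, and let $\Lambda=H_1(X,\mathbf Z)$. The cohomology ring of $X$ is $\bigwedge\Lambda^\vee$. Its homology, with the Pontryagin product $*$, is $\bigwedge\Lambda$. Subvarieties are irreducible. If $x$ is a sum of cohomology classes of positive even degrees, we put $x_k=x^k/k!$.

Fix a prime $p$ and let $R=\mathbf Z_{(p)}$. A class is *algebraic* if it is a $\mathbf Z$-linear combination of classes of subvarieties, and *$p$-algebraic* if it is an $R$-linear combination of them. An integral class is *algebraic modulo $p$* if it is congruent to an algebraic class modulo $pH^\bullet(X,\mathbf Z)$.

Let $K_0(X)$ be the Grothendieck group of coherent sheaves. The Chern classes of its elements are algebraic. For a subvariety $V$, the class $\operatorname{ch}(\mathcal O_V)$ is $[V]$ plus terms of higher degree ([9], Chapter 15). For any algebraic or topological $K$-theory class $u$, the splitting principle gives

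$$\log c(u)=\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\operatorname{ch}_j(u).\tag{1}$$

The next lemma is standard. Integrality of the Chern character is also used in [6] and [4], there to rule out smooth subvarieties.

**Lemma 2.** – (a) *If $x$ and $y$ are sums of integral classes of positive even degrees, then $x_k$ is integral and $(x+py)_k\equiv x_k \pmod p$.*

(b) *The Chern character of any topological complex vector bundle on $X$ is integral.*

*Proof.* Write $x$ as a sum of integral multiples of monomials in a basis of $\Lambda^\vee$. These terms commute and have square zero, so $x_k$ is their $k$-th elementary symmetric function. The congruence follows from $(x+py)_k=\sum_i p^ix_{k-i}y_i$.

By the Künneth formula, the $\mathbf Z/2$-graded topological $K$-theory ring of $(S^1)^{2n}$ is generated by classes pulled back from the factors. The Chern character is multiplicative, and it is integral on a circle. This proves (b). ∎

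The following proposition gathers known facts on curves (compare [3], [16] and [7], Proposition 2.11; for Pontryagin divided powers, see [12]). We include a proof because we need it for classes which may be neither principal nor ample.

**Proposition 3.** – *Let $\ell$ be a divisor class on $X$ such that $\delta=\deg \ell_n$ is prime to $p$. The following conditions are equivalent:*

(i) *$\ell_{n-1}$ is algebraic modulo $p$;*

(ii) *all the classes $\ell_k$ are $p$-algebraic;*

(iii) *every integral Hodge class of degree $2n-2$ is $p$-algebraic;*

(iv) *multiplication on $X$ by some integer prime to $p$ factors through a product of Jacobians.*

Condition (iii) is what we call the *integral Hodge conjecture for curves at $p$*. Condition (iv) amounts to the existence of an abelian variety $Y$ and of an isogeny of degree prime to $p$ from $X\times Y$ onto a product of Jacobians $J$. Indeed, given a factorization $X\to J\to X$, take for $Y$ the neutral component of the kernel of the second map.

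*Proof.* Choose a basis $(e_i,f_i)$ of $\Lambda_R$ in which $\ell=\sum e_i^*\wedge f_i^*$, and put $\gamma=\sum e_i\wedge f_i$. Under Poincaré duality,

$$\ell_{n-k}=\delta\,\gamma^{*k}/k!.$$

View the elements of $H_2(X,R)$ as skew-symmetric maps $\Lambda_R^\vee\to\Lambda_R$. Then $\gamma$ is invertible, and $f^\dagger=\gamma\circ{}^tf\circ\gamma^{-1}$ is the adjoint of an endomorphism $f$ with respect to $\ell$. The map $\beta\mapsto\beta\circ\gamma^{-1}$ identifies the Hodge classes in $H_2(X,R)$ with

$$S=\{\sigma\in\operatorname{End}(X)\otimes R\ :\ \sigma^\dagger=\sigma\}.$$

It sends $\gamma$ to $1$ and turns $f_*$ into $\sigma\mapsto f\sigma f^\dagger$. The $p$-algebraic classes therefore form an $R$-submodule $S'\subset S$ which is stable under $\sigma\mapsto f\sigma f^\dagger$, for all $f\in\operatorname{End}(X)\otimes R$. Applying this to $1+f$ and to $f$, we see that $S'$ is also stable under $\sigma\mapsto f\sigma+\sigma f^\dagger$.

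(i) ⇒ (ii). By assumption, $S'$ contains an element $\sigma=1+p\tau$ with $\tau\in S$. It is invertible in the finite $R$-algebra $\operatorname{End}(X)\otimes R$. Taking $f=\tau\sigma^{-1}$, we get $2\tau\in S'$. Since $p/2\in R$, including when $p=2$, it follows that $1=\sigma-p\tau\in S'$. So $\gamma$ is $p$-algebraic.

For a curve $C\subset X$, the class $[C]^{*k}/k!$ is algebraic, since it is the image of the fundamental class under the sum map $\operatorname{Sym}^kC\to X$. The multinomial formula then shows that $\gamma^{*k}/k!$ is $p$-algebraic.

(ii) ⇒ (iii). Let $\tau\in S$. The form $D(x,y)=\ell(\tau x,y)$ belongs to $\operatorname{NS}(X)\otimes R$. The class $\delta^{-1}D\ell_{n-2}$ corresponds to $t-\tau\in S$, where $t=\delta^{-1}\deg(D\ell_{n-1})\in R$. This identity is immediate when $\tau$ is diagonal in a symplectic basis, and over $\mathbf C$ such endomorphisms are dense among the self-adjoint ones. Thus $1$ and $t-\tau$ lie in $S'$, and so does $\tau$.

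(iii) ⇒ (iv). Write $\gamma=\sum r_i[C_i]$ with $r_i\in R$. Let $J_i$ be the Jacobian of the normalization of $C_i$, with minimal curve class $\gamma_i$, and let $h_i:J_i\to X$ be the induced homomorphism. Then

$$1=\sum r_i\,h_i\circ(\gamma_i\circ{}^th_i\circ\gamma^{-1}),$$

and the maps in parentheses belong to $\operatorname{Hom}(X,J_i)\otimes R$. It remains to clear denominators.

(iv) ⇒ (i). A product of Jacobians $J$, with its product polarization, satisfies (i), hence (iii). Suppose that $X\xrightarrow{g}J\xrightarrow{h}X$ is multiplication by an integer $m$ prime to $p$. The Hodge class $g_*\gamma$ is $p$-algebraic, hence so is $m^2\gamma=h_*g_*\gamma$. ∎

Linkage lets us pass from cycles to subvarieties.

**Lemma 4.** – *Let $\ell$ be ample and $0<k<n$. If $\ell_k$ is $p$-algebraic, then $X$ contains a subvariety of class $d\ell_k$, with $d$ prime to $p$.*

*Proof.* Let $L$ be a line bundle of class $\ell$, and let $Z$ be an effective cycle of codimension $k$. After translating its components, we may assume that $Z$ is reduced. For $N\gg0$, the sheaf $\mathcal I_Z\otimes L^N$ is globally generated and its sections embed $X\setminus Z$. By Bertini's theorem, $k$ general sections cut out a cycle $Z+Z'$, where $Z'$ is a subvariety. Its class is $N^k\ell^k-[Z]$.

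Now write $m\ell_k=[Z_1]-[Z_2]$, with $Z_1$, $Z_2$ effective and $m$ prime to $p$. Apply the construction to $Z_1$, then to $Z_1'+Z_2$, using exponents $N_1$, $N_2$ divisible by $p$. The resulting subvariety has class $m\ell_k+(N_2^k-N_1^k)\ell^k$. ∎

## 2. Subvarieties of class $d\theta_2$, $d$ odd

We work at an arbitrary prime $p$; the case in the title is $p=2$. By [7], the divided powers of a divisor class need not be algebraic modulo $p$. Cycles of codimension $p$ behave differently.

**Theorem 5.** – *Let $X$ be a complex abelian variety. For every subvariety $V$ of codimension $p$, with arbitrary singularities,*

$$c(\mathcal O_V)\equiv\exp(-[V])\pmod p .$$

*Consequently, if $z\in H^{2p}(X,\mathbf Z)$ is algebraic modulo $p$, so are all its divided powers $z_k$.*

*Proof.* Apply (1) to $\mathcal O_V$.

- The terms with $j<p$ vanish.
- The term with $j=p$ is $(-1)^{p-1}(p-1)!\,[V]$. It is congruent to $-[V]$ by Wilson's theorem.
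- For $j>p$, the integer $(j-1)!$ is divisible by $p$, and $\operatorname{ch}_j(\mathcal O_V)$ is integral by Lemma 2(b).

Hence $\log c(\mathcal O_V)=-[V]+py$, where $y$ is a sum of integral classes of positive even degrees. The first assertion follows from Lemma 2(a).

If $z\equiv\sum m_i[V_i]\pmod p$, put $u=-\sum m_i[\mathcal O_{V_i}]\in K_0(X)$. The Whitney formula and Lemma 2(a) give $c(u)\equiv\exp z$. Thus $z_k$ is congruent to the algebraic class $c_{pk}(u)$. ∎

**Theorem 6.** – *Let $X$ be a complex abelian variety of dimension $n\geq 2$, and let $\ell$ be a divisor class such that $\deg\ell_n$ is prime to $p$. The following conditions are equivalent:*

(a) *$\ell_p$ is algebraic modulo $p$;*

(b) *$\ell^p/p$ is algebraic;*

(c) *all the classes $\ell_k$ are $p$-algebraic;*

(d) *the integral Hodge conjecture for curves on $X$ holds at $p$;*

(e) *for some abelian variety $Y$, there is an isogeny of degree prime to $p$ from $X\times Y$ onto a product of Jacobians.*

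*If $\ell$ is ample and $p<n$, they are also equivalent to each of the following:*

(f) *$X$ contains a subvariety of class $d\ell_p$, with $d$ prime to $p$;*

(g) *$X$ contains a curve of class $c\ell_{n-1}$, with $c$ prime to $p$.*

*Proof.* Conditions (c), (d) and (e) are equivalent by Proposition 3. If (c) holds, the order of $\ell_p$ modulo algebraic classes is prime to $p$ and divides $p!$. It therefore divides $(p-1)!$, which is (b). Clearly (b) implies (a).

Assume (a), and write $n-1=pk+r$ with $0\le r<p$. By Theorem 5, the class

$$\ell^r\,(\ell_p)_k=\frac{(n-1)!}{k!\,(p!)^k}\ \ell_{n-1}$$

is algebraic modulo $p$. The coefficient on the right is an integer prime to $p$, since $v_p((pk+r)!)=k+v_p(k!)$. So $\ell_{n-1}$ is algebraic modulo $p$, and Proposition 3 gives (c).

Finally, (c) implies (f) and (g) by Lemma 4. Conversely, (f) implies (a), and (g) implies condition (i) of Proposition 3. ∎

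No assumption is made on the endomorphisms or on the Hodge classes of $X$. For a principal polarization and $p=2$, the equivalence of (e), (f) and (g) answers the question asked at the beginning of this Note.

**Corollary 7.** – (a) *A principally polarized abelian variety $(X,\theta)$ of dimension $n$ satisfies the integral Hodge conjecture for curves if and only if $\theta^p/p$ is algebraic for every prime $p<n$. If the ring of rational Hodge classes is generated by $\theta$, this is also equivalent to the integral Hodge conjecture in all degrees.*

(b) *Let $A$ be any complex abelian variety, and let $\ell$ be the class of the Poincaré bundle on $A\times\widehat A$. Then $A$ is a direct factor of a product of Jacobians if and only if $\ell^p/p$ is algebraic for every prime $p$.*

*Proof.* An integral class is algebraic if and only if it is $p$-algebraic for all $p$. The class $\theta^p/p$ is always algebraic for $p\ge n$, and the $\theta_k$ are indivisible for $k\le n$. So (a) follows from Theorem 6.

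In (b), the top divided power of $\ell$ has degree $\pm1$, so Theorem 6 applies to $X=A\times\widehat A$ at every prime. The integers $m$ such that multiplication by $m$ on $X$ factors through a product of Jacobians form an ideal. This ideal is $\mathbf Z$ if and only if condition (iv) of Proposition 3 holds for all $p$, and this means that $X$ is a direct factor of a product of Jacobians. Since such products are self-dual, $X$ has this property if and only if $A$ does. ∎

**Corollary 8.** – *Let $Y$ be a smooth complex cubic threefold, with intermediate Jacobian $(JY,\theta)$. The group $CH_0(Y)$ is universally trivial if and only if $\theta_2$ is algebraic. For very general $Y$, the class $\theta_2$ is not algebraic.*

*Proof.* Voisin [15] proved that $CH_0(Y)$ is universally trivial if and only if $\theta_4$ is algebraic. Since $JY$ is the Prym variety of an étale double cover [13], the class $2\theta_4$ is algebraic. So $\theta_4$ is algebraic as soon as it is $2$-algebraic, and Theorem 6 with $p=2$ gives the first assertion. For very general $Y$, the class $\theta_4$ is not algebraic [7]. ∎

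*Remark* 9. – One cannot replace codimension $2$ by codimension $3$. On the intermediate Jacobian of a very general cubic threefold, $\theta_3$ is the class of the Fano surface [5], whereas no odd multiple of $\theta_2$ or $\theta_4$ is algebraic.

The computation in Theorem 5 also applies to topological bundles. It extends the nonexistence result of [6] on $X$ from rank $2$ to all ranks up to $n-2$.

**Proposition 10.** – *Let $E$ be a topological complex vector bundle on a principally polarized abelian variety $(X,\theta)$ of dimension $n$. If $c_2(E)=d\theta_2$ with $d$ odd, then $c_{2k}(E)\equiv\theta_{2k}\pmod 2$ for all $k$. In particular, the rank of $E$ is at least $2\lfloor n/2\rfloor$.*

*Proof.* The class $u=[E]-[\det E]$ has $c_1(u)=0$ and $c_2(u)=c_2(E)$. By (1) and Lemma 2,

$$c(u)\equiv\exp\theta_2=\sum_k\frac{(2k)!}{2^kk!}\,\theta_{2k}\equiv\sum_k\theta_{2k}\pmod 2 .$$

The result follows from $c(E)=(1+c_1(E))\,c(u)$. ∎

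The bound is sharp for even $n$, since a Jacobian carries a Picard bundle of rank $n$ with total Chern class $\exp(-\theta)$ (Mattuck [11]).

## 3. Subvarieties of class $d\theta_2$, $d$ even

Let $(X,\theta)$ be a principally polarized abelian variety of dimension $n$. Let $E$ be an algebraic vector bundle of rank $2$ with $c_1(E)=a\theta$ and $c_2(E)=e\theta^2$, where $a$ and $e$ are integers. If $\lambda$ and $\mu$ are the roots of $P(T)=T^2-aT+e$, then

$$\operatorname{ch}(E)=\sum_k(\lambda^k+\mu^k)\,\theta_k .$$

This class is integral for all $a$ and $e$. The Riemann–Roch theorem therefore imposes no condition on $P$, whereas on projective space it gives Schwarzenberger's congruences ([10], Appendix One). Theorem 6 produces congruences of the same kind from the failure of the integral Hodge conjecture.

**Theorem 11.** – *The polynomial $P$ splits modulo a prime $p$ in each of the following cases:*

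(a) *the integral Hodge conjecture for curves on $X$ fails at $p$, and $p+1$ does not divide $n$;*

(b) *$(X,\theta)$ is very general and $p\le n/2$.*

The proof uses only the class of $E$ in $K_0(X)$, and rests on the following lemma.

**Lemma 12.** – *Assume that the integral Hodge conjecture for curves on $X$ fails at $p$. If $u\in K_0(X)$ has Chern character $\sum_k a_k\theta_k$, then $a_p\equiv a_1\pmod p$.*

*Proof.* By Theorem 6, the class $\theta_p$ is not algebraic modulo $p$; in particular $p<n$. The $a_k$ are integers by Lemma 2(b), and (1) reads

$$c(u)=\exp\Big(\sum_{j\ge1}(-1)^{j-1}a_j\,\theta^j/j\Big).$$

In degree $2p$, the only terms of the expansion whose denominator is divisible by $p$ are $a_1^p\theta^p/p!$ and $(-1)^{p-1}a_p\theta^p/p$. The others lie in $R\theta^p=pR\theta_p$. The theorems of Fermat and Wilson give $c_p(u)\equiv(a_1-a_p)\theta_p \pmod p$. Since $c_p(u)$ is algebraic, $p$ divides $a_1-a_p$. ∎

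*Proof of Theorem 11.* (a) Let $L$ be a line bundle of class $\theta$, and identify $X$ with its dual. The Fourier–Mukai transform acts on $K_0(X)$, and on Chern characters it sends $\theta_k$ to $(-1)^{n-k}\theta_{n-k}$ [2]. For $t\in\mathbf Z$, the transform of $E\otimes L^t$ thus has Chern character $\sum a_k\theta_k$, with

$$a_k=(-1)^k\big((\lambda+t)^{n-k}+(\mu+t)^{n-k}\big).$$

Suppose that $P$ is irreducible modulo $p$, and let $\lambda$, $\mu$ now denote its roots in $\mathbf F_{p^2}$. Put $x=\lambda+t$, $y=\mu+t$ and $N=n-p-1\ge0$. We have $x^p=y$ and $y^p=x$, so Lemma 12 gives

$$0=x^{n-1}+y^{n-1}-x^{n-p}-y^{n-p}=(y-x)(x^N-y^N).$$

Hence $(y/x)^N=1$. As $t$ runs through $\mathbf F_p$, the ratio $y/x=x^{p-1}$ takes $p$ distinct values different from $1$. These are all the nontrivial elements of the cyclic subgroup of order $p+1$ of $\mathbf F_{p^2}^*$. It follows that $p+1$ divides $N$, hence $n$, a contradiction.

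(b) On a very general principally polarized abelian variety of dimension at least $2p$, the class of every curve is divisible by $p$ ([8], Theorem 1.1). So (a) applies unless $p+1$ divides $n$.

In that case, $n-1\ge2p$ and $p+1$ does not divide $n-1$. Since $X$ is very general and relative Quot schemes are proper, $E$ specializes to a coherent sheaf on any principally polarized abelian variety of dimension $n$, with Chern character given by the same polynomial in the polarization. Specialize to $X'\times C$, with $(X',\theta')$ very general of dimension $n-1$ and $C$ an elliptic curve. Restriction to $X'$ gives an element of $K_0(X')$ with Chern character $\sum(\lambda^k+\mu^k)\theta'_k$, to which the proof of (a) applies. ∎

**Corollary 13.** – *Let $(X,\theta)$ be very general of dimension $n\ge6$, and let $V$ be a smooth subvariety of codimension $2$. Write its class as $e\theta^2$ and its canonical class as $a\theta|_V$. Then $T^2-aT+e$ splits modulo every prime $p\le n/2$. If $n$ is large enough and $|a^2-4e|\le n^6$, it splits over $\mathbf Z$, as it does for a complete intersection.*

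*Proof.* By [6], Proposition 3 and its proof, $V$ is the zero locus of a section of an algebraic rank $2$ bundle $E$ on $X$. Its Chern classes are $a\theta$ and $e\theta^2$. Here $a$ is an integer, and so is $e$ by Proposition 10. The first assertion is then Theorem 11(b).

Suppose that $\Delta=a^2-4e$ is not a square. The Kronecker symbol $(\Delta/\cdot)$ is then a nontrivial character modulo $|\Delta|$. For every $\kappa>1/(4\exp(1/2))=0.1516\ldots$, it takes the value $-1$ at a prime $p=O_\kappa(|\Delta|^\kappa)$ [14]. The polynomial is irreducible modulo such a prime. Take $\kappa=0.16$. If $|\Delta|\le n^6$ and $n$ is large, then $p\le n/2$, a contradiction. ∎

Following [6], a subvariety of codimension $2$ is called an *almost complete intersection* if it is the zero scheme of a section of an extension of two line bundles. For special $X$, neither the class $e\theta^2$ nor the ampleness of the normal bundle forces this property, however large the dimension.

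**Proposition 14.** – *For every $n\ge4$, there is a dense set of principally polarized abelian varieties $(X,\theta)$ of dimension $n$ which contain a smooth subvariety with ample normal bundle, whose class is a multiple of $\theta^2$ and which is not an almost complete intersection.*

*Proof.* Let $\pi:H\to\mathbf P^1$ be a hyperelliptic curve of genus $n-1$, with Jacobian $(J,\alpha)$. Let $\eta$ and $h$ be the classes of a point on $H$ and on $\mathbf P^1$. A normalized Poincaré bundle $\mathcal P$ of degree $n$ on $J\times H$ has $c_1(\mathcal P)=\xi+n\eta$, where $\xi\in H^1(J)\otimes H^1(H)$ and $\xi^2=-2\alpha\eta$ ([1], Chapter VIII, §2). The relative Todd class of $\pi$ is $1-n\eta$. By the Grothendieck–Riemann–Roch theorem, the rank $2$ bundle $(1\times\pi)_*\mathcal P$ has Chern character $2-\alpha h$.

Let $C$ be an elliptic curve with point class $\beta$, and put $X=J\times C$ and $\theta=\alpha+\beta$. Pulling back by a double cover $C\to\mathbf P^1$, we get a bundle $F$ on $X$ with $c_1(F)=0$ and $c_2(F)=2\alpha\beta$. For an integer $k>0$, let $M$ be a line bundle of class $k^3\alpha+(k^3-k)\beta$, and put $E=k_X^*F\otimes M$, where $k_X$ is multiplication by $k$. Then

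$$c_2(E)=c_1(M)^2+2k^4\alpha\beta=k^6\theta^2,\qquad c_1(E)^2-4c_2(E)=-8k^4\alpha\beta .$$

Let $L$ have class $\theta$, and fix $r$ such that $F\otimes L^r$ is globally generated. For $k\gg0$, the line bundle $M\otimes k_X^*L^{-r}$ is very ample, so $E$ is ample and globally generated. The zero scheme $V$ of a general section is then smooth and connected, of class $k^6\theta^2$, with ample normal bundle $E|_V$.

Suppose that $V$ is also the zero scheme of a section of an extension $E'$ of two line bundles. Then $c_2(E')=c_2(E)$. Moreover, $c_1(E')-c_1(E)$ vanishes on $V$, so it is killed by $\theta^2$. Since $n\ge4$, it is zero by the hard Lefschetz theorem. The difference $D$ of the classes of the two line bundles therefore satisfies $D^2=-8k^4\alpha\beta$.

As $\beta^2=0$, we have $D^4=0$, so the alternating form $D$ has rank at most $6<2n$. Let $(v,w)\in H_1(J,\mathbf R)\oplus H_1(C,\mathbf R)$ be a nonzero vector in its kernel. Contracting $D^2$ with this vector gives

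$$(\iota_v\alpha)\,\beta+\alpha\,(\iota_w\beta)=0 .$$

The two terms lie in different Künneth components, and $\alpha$ and $\beta$ are nondegenerate. Hence $v=w=0$, a contradiction.

The same argument applies to $f^*E$, for any principally polarized $(X',\theta')$ with an isogeny $f:X'\to X$ such that $f^*\theta$ is a multiple of $\theta'$. These $(X',\theta')$ are dense in the moduli space, because $\operatorname{Sp}_{2n}(\mathbf Q)$ is dense in $\operatorname{Sp}_{2n}(\mathbf R)$. ∎
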